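\documentclass[11pt]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\usepackage[T1]{fontenc}
\usepackage[utf8]{inputenc}
\usepackage[a4paper,centering]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}
\numberwithin{equation}{section}

\def\R{\mathbb{R}}
\def\E{\mathcal{E}}
\def\Sol{\mathcal{S}}
\def\K{\mathcal{K}}
\def\Op{\mathcal{O}}
\def\haus{\mathcal{H}^{N-2}}
\def\eps{\varepsilon}
\DeclareMathOperator{\dive}{div}
\DeclareMathOperator{\tr}{tr}

\begin{document}

\title[Degenerate isotropic variational problems]%
{Degenerate isotropic variational problems:\\
$C^1$ regularity of minimizers in every dimension}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that Lipschitz local minimizers of
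$\int [g(|\nabla u|)+h(x,u)]\,dx$ are continuously differentiable, in every
dimension, when $g$ is locally uniformly convex, however irregular, and when
$g(|\cdot|)$ is strictly convex and $C^2$, however degenerate.
In dimension three the two failures of ellipticity may occur together.
The proof rests on a rigidity theorem for entire solutions which attain their
Lipschitz constant.
\end{abstract}

\maketitle

\section{Introduction}

We study the local minimizers of the functional
\[
F(u):=\int_\Omega\left[g(|\nabla u|)+h(x,u)\right]dx,
\]
where $\Omega\subseteq\R^N$ is open, $g$ is convex and increasing, and $h$ is
Lipschitz continuous, but not necessarily convex, in the variable $u$.

When $\Omega$ is a ball and the data are radial, Crasta and Malusa \cite{CM}
obtained Lipschitz minimizers without any smoothness or ellipticity of $g$,
together with Euler--Lagrange inclusions in which the momentum is continuous.
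If $g$ is strictly convex, these radial minimizers are therefore of class
$C^1$. Without symmetry, Lipschitz bounds are now available for large classes
of Lagrangians, including non-coercive ones (see, e.g.,
\cite{BBM,BB,EPT,GiT} and \cite[Chapter~1]{Giu}). Whether strict convexity
still makes the gradient continuous is the degenerate form of Hilbert's
nineteenth problem.

The classical answers require the ratio $s\,g''(s)/g'(s)$ to stay between two
positive constants \cite{Ura,Uhl,Lie}. A corner of $g(|\cdot|)$ at the origin
can also be allowed \cite{Tsu}. If ellipticity fails on a sphere
$\{|\xi|=s\}$, the methods of \cite{SV,CF} give information on the gradient
only outside the convex hull of that sphere. In the plane, De Silva and Savin
\cite{DS} proved $C^1$ regularity for strictly convex Lagrangians whose
Hessian is locally bounded on at least one side; see \cite{LL,Lle} for later,
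mostly planar, results. In higher dimension Mooney \cite{Moo} treated finitely
many degeneracy points lying in a two-dimensional plane. He also constructed a
strictly convex Lagrangian in $\R^4$, degenerate only on a torus, with a
Lipschitz minimizer which is not $C^1$. To our knowledge, for $N\geq3$ the
question was open for isotropic Lagrangians even when ellipticity fails on a
single sphere.

\smallskip
We show that, for isotropic Lagrangians, a one-sided bound on $g''$ is enough
in every dimension (Theorem~\ref{t:main}). The bound may be from below, and
then $g$ may have a dense set of corners. It may be from above, and then $g''$
may vanish on any closed nowhere dense set. In dimension three both defects
are allowed at once. In particular, for $C^2$ isotropic Lagrangians, strict
convexity is \emph{necessary and sufficient} for the $C^1$ regularity of
Lipschitz minimizers (Corollary~\ref{c:iff}). The cases that we do not reach
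are listed in Remark~\ref{r:open}.

Our starting point is an \textsl{a-priori} estimate: a gradient which is close
to a non-zero constant in mean is close to it uniformly
(Section~\ref{s:apriori}). It is obtained by De Giorgi's iteration, applied to
convex functions of the gradient as in \cite{CF,Moo}. The main difficulty is
to find a scale at which this estimate applies. A blow-up reduces the question
to entire solutions which attain their Lipschitz constant. In
Section~\ref{s:entire} we prove that the maximal slope spreads along a whole
hyperplane, on which the solution is constant, and we deduce that the solution
is affine. The spreading comes from a maximum principle in two variables, in
the spirit of Ishii and Lions \cite{IL}. It uses only the \emph{sign} of the
ratio $s\,g''/g'$, and this is where isotropy is decisive.
Section~\ref{s:proof} contains the end of the proof and some applications.

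\section{Notation and preliminaries}

Throughout, $N\geq2$, $x=(x',x_N)$, $e:=e_N$, and $B_r(x)$ is the open ball,
with $B_r:=B_r(0)$. For a unit vector $\omega$ we set
\[
\Pi_\omega:=I-\omega\otimes\omega,\qquad
\Delta_\omega w:=\tr(\Pi_\omega D^2w),\qquad
w_{\omega\omega}:=D^2w[\omega,\omega].
\]
In $\Delta_\nu w$ and $w_{\nu\nu}$ the direction is $\nu=\nabla w/|\nabla w|$.
Bounds on the gradient of a Lipschitz function are meant almost everywhere.

Given a convex non-decreasing function $g\colon[0,+\infty[\to\R$, we set
$G(\xi):=g(|\xi|)$. We call $s>0$ an \textsl{elliptic slope} if
$t\mapsto g(t)-ct^2$ is convex near $s$ for some $c>0$. The open set of
elliptic slopes is denoted by $\E$. If $\E$ is dense in $]0,+\infty[$, then
$G$ is strictly convex and $g'>0$ on $]0,+\infty[$.

A locally Lipschitz function $u$ is a \textsl{local minimizer} of $F$ if no
perturbation $\varphi\in C_c^\infty(\Omega)$ decreases the integral over the
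support of $\varphi$. A Lipschitz function $u$ is a \textsl{solution with
datum} $f\in L^\infty$ if there is a bounded vector field $p$, the
\textsl{momentum}, satisfying the Euler--Lagrange inclusions
\begin{equation}\label{f:EL}
p\in\partial G(\nabla u)\quad\text{a.e.},\qquad \dive p=f .
\end{equation}

\section{The regularity theorem and a-priori estimates}\label{s:apriori}

\begin{theorem}\label{t:main}
Let $g\colon[0,+\infty[\to\R$ and $h\colon\Omega\times\R\to\R$ satisfy:
\begin{itemize}
\item[(g1)] $g$ is convex and non-decreasing, and $\E$ is dense in
$]0,+\infty[$.
\item[(g2)] At least one of the following conditions holds:
\begin{itemize}
\item[(a)] $\E=\,]0,+\infty[$;
\item[(b)] $g\in C^1([0,+\infty[)$, $g'(0)=0$, and $g'$ is locally Lipschitz
in $]0,+\infty[$;
\item[(c)] $N\leq3$.
\end{itemize}
\item[(h1)] $h$ is a Borel function, $h(\cdot,0)\in L^1_{\rm loc}$, and
$h(x,\cdot)$ is locally Lipschitz, locally uniformly in $x$. If (a) fails,
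$\partial_th$ exists and is locally Lipschitz in $\Omega\times\R$.
\end{itemize}
Then the following hold.
\begin{itemize}
\item[(i)] Every locally Lipschitz local minimizer of $F$ belongs to
$C^1(\Omega)$.
\item[(ii)] If $\Omega=\R^N$ and $h=0$, every globally Lipschitz local
minimizer is affine.
\end{itemize}
\end{theorem}

\begin{remark}\label{r:C2}
If $g$ is strictly convex and $C^2$ in $]0,+\infty[$, then $\E=\{g''>0\}$ is
automatically dense. No growth condition is imposed on $g$, and no convexity
on $h$.
\end{remark}

From now on (g1) and (g2) are in force. We set $\|f\|_*:=\|f\|_\infty$ in
case (a), and $\|f\|_*:=\|f\|_\infty+\operatorname{Lip}f$ otherwise. If $u$ is
a solution with datum $f$, then $(u(x_0+rx)-u(x_0))/r$ is a solution with
datum $rf(x_0+rx)$.

\begin{lemma}\label{l:basic}
(i) In every ball compactly contained in $\Omega$, a locally Lipschitz local
minimizer of $F$ is a solution with a datum $f$ such that $\|f\|_*<+\infty$.
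If $h=0$, then $f=0$.

(ii) Let $G_k$ be convex functions converging locally uniformly to $G$. Let
$u_k$ be equi-Lipschitz solutions for $G_k$, with data
$f_k\overset{*}{\rightharpoonup}f$, and let $u_k\to u$ locally uniformly.
Then $\nabla u_k\to\nabla u$ in $L^1_{\rm loc}$, and $u$ is a solution with
datum $f$.
\end{lemma}

\begin{proof}
(i) Let $H$ be a local Lipschitz constant of $h(x,\cdot)$. The functional
$(V,\varphi)\mapsto\int[G'(\nabla u;V)+H|\varphi|]$ is sublinear and
continuous on $L^1\times L^1$. By minimality it is non-negative on the pairs
$(\nabla\varphi,\varphi)$, $\varphi\in C_c^\infty$. The Hahn--Banach theorem
gives \eqref{f:EL} with $|f|\leq H$. If (a) fails, we replace $H|\varphi|$ by
$\partial_th(x,u)\varphi$ and obtain $f=\partial_th(x,u)$.

(ii) The momenta $p_k$ are uniformly bounded. Fix a measurable selection
$\bar p\in\partial G(\nabla u)$ and $0\leq\eta\in C_c^\infty$. Testing with
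$\eta(u_k-u)$ we get
\[
\int\eta\,[G(\nabla u_k)-G(\nabla u)-\bar p\cdot\nabla(u_k-u)]
\leq\int\eta\,(p_k-\bar p)\cdot\nabla(u_k-u)+o(1)\to0 .
\]
By strict convexity $\nabla u_k\to\nabla u$ locally in measure. Hence every
weak$^*$ limit point of $(p_k)$ satisfies \eqref{f:EL}.
\end{proof}

We shall use the following approximation. Let $u$ be a solution in $B_1$ with
$|\nabla u|\leq L$ and $\|f\|_*\leq1$. We may modify $g$ beyond $L+1$ so that
$g''=1$ there. Let $\gamma_n(s)$ be the sum of $s/n$ and of an even
mollification, at scale $1/n$, of the odd extension of $g'$. Set
$G_n(\xi):=g(0)+\int_0^{|\xi|}\gamma_n$. Choose smooth $f_n\to f$ a.e., with
$\|f_n\|_*\leq2$, and $f_n=0$ if $f=0$. Let $u_n$ minimize
$\int_{B_1}[G_n(\nabla v)+f_nv]$ in $u+W^{1,2}_0(B_1)$.

The functions $u_n$ are smooth in $B_1$ and bounded in $W^{1,2}$. They
converge weakly to $u$, which by \eqref{f:EL} is the unique minimizer of the
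limit functional. For $|\xi|\geq L+2$ the eigenvalues of $D^2G_n(\xi)$ lie
between two positive constants independent of $n$. Testing the differentiated
equation with $\eta^2(\pm\partial_iu_n-k)_+$, $k\geq L+2$, we see that
$\pm\partial_iu_n$ belongs to a De Giorgi class above the level $L+2$. Local
boundedness in such classes \cite[Chapter~7]{Giu} gives
\[
|\nabla u_n|\leq L_1=L_1(N,g,L)\qquad\text{in }B_{7/8},
\]
as in \cite{CE}. By Lemma~\ref{l:basic}(ii), $u_n\to u$ uniformly and
$\nabla u_n\to\nabla u$ in $L^1$ on $B_{3/4}$.

We write $q:=|\nabla u_n|$, $\nu:=\nabla u_n/q$ and $\gamma:=\gamma_n(q)$. The
matrix $A:=D^2G_n(\nabla u_n)$ has the eigenvalue $\gamma_n'(q)$ along $\nu$
and $\gamma/q$ on $\nu^\perp$. For large $n$, $\gamma_n$ is bounded above and
away from zero on compact subsets of $]0,+\infty[$, and $\gamma_n'$ is bounded
away from zero on compact subsets of $\E$. Constants denoted by $c,C$ are
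positive and independent of $n$.

\begin{lemma}\label{l:cacc}
Let $s_0<s_1<s_2$ with $[s_0,s_2]\subset\E$. Let
$\Phi\in C^2(\overline B_{L_1})$ be convex and non-negative, with
\begin{equation}\label{f:Phi}
\begin{gathered}
\Phi+|D^2\Phi|\leq C_0,\qquad |D\Phi|^2\leq C_0\Phi,\\
D^2\Phi=0\ \text{ if }|\xi|\leq s_0,\qquad
C_0D^2\Phi\geq\Phi I\ \text{ if }|\xi|\geq s_1 .
\end{gathered}
\end{equation}
Evaluate $\Phi$ and its derivatives at $\nabla u_n$, and set
$Q:=\tr(D^2\Phi\,D^2u_n\,A\,D^2u_n)\geq0$. Then, for large $n$,
\begin{equation}\label{f:cacc}
\int\eta^2Q\leq C\int_{\{\Phi>0\}}\left(\eta^2+|\nabla\eta|^2+|\eta D^2\eta|\right)
\qquad\forall\eta\in C_c^\infty(B_{3/4}).
\end{equation}
Moreover, where $q\geq s_1$ we have $\Phi|D\nu|^2\leq CQ$. If, in addition,
$q$ lies in a given compact subset of $\E$, then $\Phi|D^2u_n|^2\leq CQ$.
\end{lemma}

\begin{proof}
Let $X:=D\Phi(\nabla u_n)$ and $\Pi:=\Pi_\nu$. Both $X$ and $DX$ vanish a.e.\
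outside $\{\Phi>0\}$, and $DX=0$ where $q\leq s_0$. Where $q\geq s_0$ we have
$A\geq c\Pi$, and $A\geq cI$ on compact sets of elliptic slopes. Since
$(D^2\Phi)^2\leq C_0D^2\Phi$ and $q|D\nu|=|D^2u_n\Pi|$, we obtain the last two
assertions of the lemma, together with
\begin{equation}\label{f:Q}
|DX\,\Pi|^2+|X|^2|D\nu|^2\leq CQ\quad\text{if }q\geq s_1,
\qquad |DX|^2\leq CQ\quad\text{if }q\leq s_2 .
\end{equation}
In case (a) the second inequality holds everywhere.

Let $p:=DG_n(\nabla u_n)=\gamma\nu$ and $\zeta:=\eta^2$. Differentiating
$\dive p=f_n$ in $x_k$, testing with $\zeta X_k$ and summing, we get
\[
\int\zeta Q=-\int\nabla\zeta\cdot\partial_Xp+\int f_n\dive(\zeta X).
\]
Call a term \textsl{admissible} if it is bounded by a multiple of the
right-hand side of \eqref{f:cacc} plus
$C\int_{\{\Phi>0\}}|\eta|(|\eta|+|\nabla\eta|)\sqrt Q$. By Young's inequality
it is enough to show that both terms are admissible. For the second one this
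follows from \eqref{f:Q} in case (a), and from an integration by parts
otherwise.

Write $p=p^0+p^1$ with $p^1:=\beta(\gamma)p$, where $\beta$ is smooth,
$\beta=0$ below $\gamma_n(s_1)$, $\beta=1$ above $\gamma_n(s_2)$, and
$|\beta|+|\beta'|\leq C$. For vector fields $V,W$ it holds that
\begin{equation}\label{f:parts}
-\int\nabla\zeta\cdot\partial_VW=\int W\cdot(D^2\zeta\,V+\nabla\zeta\dive V).
\end{equation}
Taking $(V,W)=(X,p^0)$, the contribution of $p^0$ is admissible by
\eqref{f:Q}. Next,
$\partial_Xp^1=\partial_{\Pi X}p^1+(X\cdot\nu)\partial_\nu p^1$. For the first
summand we use \eqref{f:parts} with $(V,W)=(\Pi X,p^1)$, and the bound
$|\dive(\Pi X)|\leq C(|DX\,\Pi|+|X||D\nu|)\leq C\sqrt Q$ on $\{q\geq s_1\}$.
For the second one, the equation reads $\partial_\nu\gamma=f_n-\gamma\dive\nu$.
Thus $|X||\partial_\nu p^1|\leq C|X|(1+|D\nu|)\leq C(|X|+\sqrt Q)$ on
$\{q\geq s_1\}$.
\end{proof}

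\begin{lemma}\label{l:eps}
Let $u$ be a solution in $B_1$ with $|\nabla u|\leq L$ and $\|f\|_*\leq1$.
\begin{itemize}
\item[(i)] For $0<b<b'$ there is $\eps=\eps(N,g,L,b,b')>0$ such that, if
$|\{|\nabla u|>b\}|\leq\eps$, then $|\nabla u|\leq b'$ in $B_{1/2}$.
\item[(ii)] For $m,\delta>0$ there is $\eps=\eps(N,g,L,m,\delta)>0$ such that,
if $|\xi_0|=m$ and $\int_{B_1}|\nabla u-\xi_0|\leq\eps$, then
$|\nabla u-\xi_0|\leq\delta$ in $B_{1/2}$.
\end{itemize}
\end{lemma}

\begin{proof}
\textsl{Step 1: the iteration.}
Let $w\colon\overline B_{L_1}\to[0,\kappa]$ be Lipschitz, and set
$w_n:=w(\nabla u_n)$. Assume that the functions $\Phi_k$,
$k\in[0,\kappa/2]$, satisfy \eqref{f:Phi} with the same constants, and that
\begin{equation}\label{f:w}
\Phi_k=0\ \text{on }\{w\leq k\},\qquad \Phi_k\geq c(w-k)_+^4,\qquad
\Phi_k|\nabla w_n|^2\leq CQ_k ,
\end{equation}
where $Q_k$ is associated with $\Phi_k$. Let $Y(k,r):=|\{w_n>k\}\cap B_r|$.
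Take $k<k'\leq\kappa/2$, $1/2\leq r'<r\leq3/4$, and a standard cut-off $\eta$
between $B_{r'}$ and $B_r$. Set $v:=(w_n-\frac{k+k'}2)_+$. By \eqref{f:cacc},
\eqref{f:w} and H\"older's inequality,
\[
\int|\nabla(\eta v)|\leq C(k'-k)^{-2}(r-r')^{-1}Y(k,r).
\]
The Sobolev inequality then gives
\[
Y(k',r')\leq C\left[(k'-k)^{-3}(r-r')^{-1}Y(k,r)\right]^{\frac N{N-1}} .
\]
Iterating along dyadic sequences we find $\eps_0>0$, independent of $n$, such
that $Y(0,3/4)\leq\eps_0$ implies $w_n\leq\kappa/2$ in $B_{1/2}$. Since
$\nabla u_n\to\nabla u$ in $L^1(B_{3/4})$, it remains to choose $w$ and
$\Phi_k$.

\smallskip
\textsl{Step 2: proof of (i).}
Choose $[b_1,b_1+\kappa]\subset\E\,\cap\,]b,b'[$ and
$[s_0,s_2]\subset\E\,\cap\,]0,b[$. Take
$w:=\min\{(|\xi|-b_1)_+,\kappa\}$ and $\Phi_k:=(|\xi|-b_1-k)_+^4$. Then
\eqref{f:Phi} holds. So does \eqref{f:w}, because $\nabla w_n=0$ a.e.\ unless
$q\in[b_1,b_1+\kappa]$.

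\smallskip
\textsl{Step 3: proof of (ii).}
We may assume that $\xi_0=me$, $m<L_1$ and $\delta<m/2$. Choose
$[s_0,s_2]\subset\E\,\cap\,]0,m/2[$. Subtracting a suitable affine function
from $(|\xi|-s_0)_+^3$, we obtain a convex $C^2$ function $\Phi^1$ which is
negative at $\xi_0$, is affine and positive on $\overline B_{s_0}$, and is
uniformly convex on $\{s_1\leq|\xi|\leq L_1\}$. For $k\in[0,\kappa]$ consider
the truncated pyramids
\[
K_k:=\{m_--k\leq\xi_N\leq m_++k,\quad |\xi_i|\leq(\kappa+k)\xi_N\ \
\forall i<N\}.
\]
We first choose elliptic slopes $m_-<m<m_+$ close to $m$, and then $\kappa$
small, so that $K_\kappa\subset B_\delta(\xi_0)\cap\{\Phi^1<0\}$ and $|\xi|$
stays in a compact subset of $\E$ on the horizontal faces of all the $K_k$.
Set
\[
w:=\max\Big\{0,\ m_--\xi_N,\ \xi_N-m_+,\ \max_{i<N}|\xi_i|/\xi_N-\kappa\Big\}
\ \text{ in }K_\kappa,\qquad w:=\kappa\ \text{ elsewhere}.
\]
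This function vanishes in a neighborhood of $\xi_0$.

Write $K_k=\{\ell_j\leq0,\ 1\leq j\leq2N\}$ by means of the affine functions
in its definition, and let $P_k:=\sum_j(\ell_j)_+^4$. Then
$P_k\geq c(w-k)_+^4$ and $(DP_k\cdot v)^2\leq\frac43P_k\,D^2P_k[v,v]$. By the
latter inequality, $\Phi^0_k:=(1+|\xi|^2/(6L_1^2))P_k$ satisfies
$D^2\Phi_k^0\geq cP_kI$ on $\overline B_{L_1}$. Let $\mu$ be smooth and
convex, with $\mu(t)=t_+$ for $|t|\geq1$, and define
\[
\Phi_k:=\Phi^0_k+\mu(\lambda\Phi^1-\Phi_k^0).
\]
For large $\lambda$ we have $\Phi_k=\Phi^0_k$ in a fixed neighborhood of
$K_\kappa$, and $\Phi_k=\lambda\Phi^1$ on $\overline B_{s_0}$. Moreover
$P_k\leq\Phi_k\leq CP_k$ and
$D^2\Phi_k\geq(1-\mu')D^2\Phi_k^0+\mu'\lambda D^2\Phi^1$. Hence \eqref{f:Phi}
holds.

At almost every point, $\nabla w_n$ is either zero, or
$\pm\nabla(\nu_i/\nu_N)$, or $\pm\nabla\partial_Nu_n$. The last case occurs
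only when $\nabla u_n$ lies on a horizontal face. Thus \eqref{f:w} follows
from Lemma~\ref{l:cacc}.
\end{proof}

\begin{remark}\label{r:usc}
Let $u_k\to u$ be as in Lemma~\ref{l:basic}(ii), with $G_k=G$ and $\|f_k\|_*$
bounded. If $\liminf_k\|\nabla u_k\|_{L^\infty(B_r(x))}\geq M$ for all $r>0$,
then $\|\nabla u\|_{L^\infty(B_r(x))}\geq M$ for all $r>0$. This follows from
Lemma~\ref{l:eps}(i) and the convergence of the gradients in measure.
\end{remark}

\section{Rigidity of entire solutions}\label{s:entire}

Fix $M>0$. Let $\Sol$ be the class of solutions in $\R^N$ with $f=0$ and
$|\nabla u|\leq M$. It is invariant under isometries, rescalings, addition of
constants and change of sign. For $u\in\Sol$ we consider the closed set
\[
Z=Z(u):=\{x:\ \|\nabla u\|_{L^\infty(B_r(x))}=M\ \ \forall r>0\}.
\]
A point $x\in Z$ is \textsl{flat} if $|\nabla u-\xi|\leq M/8$ near $x$ for
some $\xi$ with $|\xi|=M$. It is \textsl{regular} if
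$\|\nabla u-\xi\|_{L^\infty(B_r(x))}\to0$ as $r\to0$ for some such $\xi$; then
$u$ is differentiable at $x$, with gradient $\xi$. A segment from $x$ to
$y\neq x$ is \textsl{steep} if $u(y)-u(x)=M|y-x|$.

\begin{theorem}\label{t:rigid}
If $u\in\Sol$ has a flat point, then $u$ is affine and $|\nabla u|=M$.
\end{theorem}

We first show that few points of $Z$ fail to be regular.

\begin{lemma}\label{l:reg}
$\haus$-almost every point of $Z$ is regular.
\end{lemma}

\begin{proof}
Choose intervals $[k_j,k_j']\subset\E\,\cap\,]0,M[$ with $k_j\to M$. Let
$\zeta_j$ be smooth, equal to $0$ up to the midpoint of the $j$-th interval,
and increasing to the value $1$, which it takes exactly on $[k_j',+\infty[$.
Lemma~\ref{l:cacc} with $\Phi=(|\xi|-k_j)_+^4$ bounds $\zeta_j(q)\nu$ in
$W^{1,2}_{\rm loc}$. Hence
$V_j:=\zeta_j(|\nabla u|)\nabla u/|\nabla u|\in W^{1,2}_{\rm loc}$. By the
density theorem \cite[Section~2.4.3]{EG}, at $\haus$-a.e.\ $x$ we have
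$r^{2-N}\int_{B_r(x)}|DV_j|^2\to0$ for all $j$.

Let $u_0$ be a blow-up limit of $u$ at such a point $x\in Z$. By Poincar\'e's
inequality and Lemma~\ref{l:basic}(ii), the fields $V_j$ associated with $u_0$
are constant. By Remark~\ref{r:usc}, $|\nabla u_0|>k'_j$ on a set of positive
measure. Hence $|V_j|\equiv1$ for all $j$, so that $u_0$ is affine with slope
$M$. Lemma~\ref{l:eps}(ii) shows that $x$ is regular.
\end{proof}

The points of $Z$ which are not flat form a closed set $S$, with $\haus(S)=0$.
Consequently, for every hyperplane $P$,
\begin{equation}\label{f:conn}
P\setminus S\ \text{ is connected and dense in }P .
\end{equation}

After a rescaling, the approximation of Section~\ref{s:apriori} is available
in any ball. Where $\nabla u_n\neq0$, the equation becomes
\begin{equation}\label{f:nondiv}
\mathcal L_nu_n=0,\qquad
\mathcal L_nw:=\Delta_\nu w+a_n(|\nabla w|)\,w_{\nu\nu},\qquad
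a_n(s):=\frac{s\gamma_n'(s)}{\gamma_n(s)}>0 .
\end{equation}
For large $n$, $a_n\geq c$ on compact subsets of $\E$. In case (b), $a_n\leq C$
on compact subsets of $]0,M+1[$.

We shall use the following \textsl{comparison principle}. Let $U$ be bounded
and open, let $w\in C^2(U)\cap C(\overline U)$, and assume that
$\nabla w\neq0$ and $\mathcal L_nw<0$ in $U$ for all large $n$. Then $u-w$
attains its maximum over $\overline U$ on $\partial U$, because $u_n-w$ has no
interior maximum. The symmetric statement holds if $\mathcal L_nw>0$.

\begin{lemma}\label{l:oblique}
Let $\ell$ be affine, with $\nabla\ell=be$ and $0<|b|\leq M$, and let
$u\geq\ell$ near $\bar x$. Assume that $\Psi\in C^2$, restricted to
$\{u=\ell\}$, has a local maximum at $\bar x$, and that
$\nabla_{x'}\Psi(\bar x)\neq0$. Then $\partial_N\Psi(\bar x)=0$, and (b) does
not hold.
\end{lemma}

\begin{proof}
We may assume that $\Psi(\bar x)=0$ and, subtracting $|x-\bar x|^4$, that the
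maximum is strict. Let $\phi:=e^{\alpha\Psi}$. At $\bar x$ we have
$\Delta_e\phi\geq c\alpha^2-C\alpha$ and
$\phi_{ee}\geq\alpha^2(\partial_N\Psi)^2-C\alpha$. Suppose that
$\partial_N\Psi(\bar x)\neq0$, or that (b) holds. Choosing $\alpha$ large, then
a small ball $U$ around $\bar x$, and then $\eps$ small, we get
$\mathcal L_n(\ell+\eps\phi)>0$ in $U$. On the compact set
$\partial U\cap\{\phi\geq1\}$ we have $u>\ell$. Hence, for small $\eps$, the
function $u-\ell-\eps\phi$ is larger on $\partial U$ than at $\bar x$, against
the comparison principle.
\end{proof}

The next lemma is the key tool. It requires no bound on $a_n$. For $x\neq y$
we write $s:=|y-x|$ and $\omega:=(y-x)/s$.

\begin{lemma}\label{l:two}
Let $\K\subset\R^{2N}$ be compact, and let $\Op\subset\K\cap\{x\neq y\}$ be
open. Let $\Lambda\in C^2(\R)$ have bounded first and second derivatives.
Assume that $\phi\in C(\K)\cap C^2(\Op)$ satisfies in $\Op$
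\begin{gather}
\begin{gathered}
|\nabla\phi|\leq C,\qquad
|\Pi_\omega\nabla_x\phi|+|\Pi_\omega\nabla_y\phi|\leq Cs,\\
|D^2\phi|\leq C/s,\qquad |\nabla(\nabla_x\phi+\nabla_y\phi)|\leq C,
\end{gathered}\label{f:two1}\\
\begin{gathered}
\min\{D^2_x\phi[\omega,\omega],\,D^2_y\phi[\omega,\omega]\}
\geq c+M^2\|\Lambda''\|_\infty,\\
\textstyle\sum_iD^2\phi[(v_i,v_i),(v_i,v_i)]\geq cs,
\end{gathered}\label{f:two2}
\end{gather}
where $(v_i)$ is an orthonormal basis of $\omega^\perp$. Then, for all small
$\eps>0$, the function
\[
\Theta_\eps(x,y):=Ms-u(y)+u(x)
+\eps\left[\Lambda(u(y))-\Lambda(u(x))-\phi(x,y)\right]
\]
attains its minimum over $\K$ at some point of $\K\setminus\Op$.
\end{lemma}

\begin{proof}
Otherwise, for large $n$, the function obtained by replacing $u$ with $u_n$
has a minimum point $(x,y)\in\Op$. Set $w:=u_n-\eps\Lambda(u_n)$. The first
order conditions are
\[
\nabla w(x)=M\omega+\eps\nabla_x\phi,\qquad
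\nabla w(y)=M\omega-\eps\nabla_y\phi .
\]
Hence $q=M+O(\eps)$ at both points, and the directions $\nu_x,\nu_y$ of the
two gradients lie within $C\eps s$ of $\omega$. By \eqref{f:nondiv},
\begin{equation}\label{f:sign}
\Delta_\nu w=-a_n(q)\left(w_{\nu\nu}+\eps\Lambda''(u_n)q^2\right).
\end{equation}
The second order condition in the direction $(0,\nu_y)$ gives
\[
w_{\nu\nu}(y)\leq\frac Ms|\Pi_\omega\nu_y|^2-\eps D^2_y\phi[\nu_y,\nu_y]
\leq-\eps\left(c+M^2\|\Lambda''\|_\infty\right)+C\eps^2 .
\]
For small $\eps$, \eqref{f:sign} yields $\Delta_\nu w(y)>0$. In the same way,
the direction $(\nu_x,0)$ yields $\Delta_\nu w(x)<0$.

Choose orthonormal bases $(v_i^x)$ of $\nu_x^\perp$ and $(v_i^y)$ of
$\nu_y^\perp$ within $C\eps s$ of $(v_i)$. The second derivative of $Ms$ along
$(v_i^x,v_i^y)$ is at most $M|v_i^y-v_i^x|^2/s\leq C\eps^2s$. By the last two
bounds in \eqref{f:two1}, the second derivatives of $\phi$ along
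$(v_i^x,v_i^y)$ and along $(v_i,v_i)$ differ by at most $C\eps s$. Summing the
second order conditions in these directions we obtain
\[
0\leq-\Delta_\nu w(y)+\Delta_\nu w(x)-c\eps s+C\eps^2s ,
\]
which is false for small $\eps$.
\end{proof}

\begin{lemma}\label{l:steep}
If $u\in\Sol$ has a steep segment with direction $e$, then $\nabla u=Me$ in a
slab $\{t_1<x_N<t_2\}$.
\end{lemma}

\begin{proof}
\textsl{Case 1: $\partial_Nu=M$ along some vertical half-line.}
Replacing $u$ with $-u(-x)$, we may assume that the half-line points upwards.
On it $u=\ell:=Mx_N+\text{const}$. Using the Lipschitz bound between a given
point and points going to infinity on the half-line, we get $u\geq\ell$ in
$\R^N$. (This observation is familiar for infinity harmonic functions
\cite{CrE}.) The closed set $\Gamma:=\{u=\ell\}$ is invariant under upward
translations. If it contains a vertical line, the same argument gives
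$u\leq\ell$, and we are done. Otherwise $x_N$ is bounded below on $\Gamma$
over bounded sets of $x'$.

Let $T(x'):=\sup\{\frac\pi2-\arctan x_N:\ (x',x_N)\in\Gamma\}$, with
$\sup\emptyset:=0$. Suppose that $T(x_1')<T(x_0')$. For small $\eta>0$, the
supremum over $\Gamma$ of
\[
\Psi:=\tfrac\pi2-\arctan x_N-\eta|x'-x_1'|^2
\]
exceeds $T(x_1')\geq0$. It is therefore attained, at a point with
$x'\neq x_1'$. There $\nabla_{x'}\Psi\neq0$ and $\partial_N\Psi\neq0$, against
Lemma~\ref{l:oblique}. Thus $T$ is constant and $\Gamma$ is a half-space.

\smallskip
\textsl{Case 2: there is no such half-line.}
Let $\theta$ be smooth and bounded, with $\theta'>0$. Let $T(x')$ be the
supremum of $\theta(y_N)-\theta(x_N)$ over the steep segments with direction
$e$ lying over $x'$, with $\sup\emptyset:=0$. We claim that $T$ is constant.

Suppose that $T(x_1')<T(x_0')$, and maximize
\[
\Psi(x,y):=\theta(y_N)-\theta(x_N)-\eta|x'-x_1'|^2
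\]
over the steep segments with direction $e$. For small $\eta$ the supremum
exceeds $T(x_1')\geq0$. Along a maximizing sequence, $x'$ is bounded, $x_N$ is
bounded above and $y_N$ is bounded below. Since there are no steep vertical
half-lines, the supremum is attained, at a pair $(\bar x,\bar y)$ with
$\bar x'\neq x_1'$. At this pair $\partial_{x_N}\Psi$, $\partial_{y_N}\Psi$
and $\nabla_{x'}\Psi+\nabla_{y'}\Psi$ are all different from zero. Hence, for
large $\alpha$, the function
\[
\phi:=e^{\alpha\Psi}-|(x,y)-(\bar x,\bar y)|^4-K|\omega-e|^2
\]
satisfies \eqref{f:two2}, with $\Lambda=0$, in a small closed ball $\K$ around
$(\bar x,\bar y)$. The ball does not depend on $K$, because $\omega$ is
constant in the directions occurring in \eqref{f:two2}. Condition
\eqref{f:two1} holds since $s$ is bounded away from zero in $\K$.

For large $K$, by compactness, $\phi<\phi(\bar x,\bar y)$ at every pair in
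$\partial\K$ which bounds a steep segment. Hence, for small $\eps$,
$\Theta_\eps>\Theta_\eps(\bar x,\bar y)$ on $\partial\K$. This contradicts
Lemma~\ref{l:two} and proves the claim.

Finally, let the given segment lie between the heights $t_1<t_2$, and let
$\theta$ tend uniformly to $\max\{t_1,\min\{t,t_2\}\}$. The claim shows that
on every vertical line the part between these heights is steep.
\end{proof}

\begin{lemma}\label{l:plane}
If $u\in\Sol$ has no steep segments, then every flat point lies on a
hyperplane contained in $Z$ on which $u$ is constant.
\end{lemma}

\begin{proof}
We may assume that $u$ vanishes at the flat point, and that
$|\nabla u-Me|\leq M/8$ in a ball $B$ around it. Near that point
$\Sigma:=\{u=0\}$ is a Lipschitz graph $\{x_N=\chi(x')\}$. Let
$\Gamma:=Z\cap\Sigma$. The first step is a maximum principle for $\Gamma$ of
the type studied by White \cite{Whi}.

\smallskip
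\textsl{Step 1: if $\psi\in C^2$, restricted to $\Gamma$, has a local maximum
at $x_0\in B$, then $\Delta_\omega\psi(x_0)\leq0$ for some unit vector $\omega$
with $\omega_N\geq1/2$.}

Assume the contrary. Subtracting $|x-x_0|^4$ and a constant from $\psi$, we
find a ball $U=B_r(x_0)$ with $B_{2r}(x_0)\subset B$ such that $\psi(x_0)>0$,
$\psi<0$ on $\Gamma\cap\partial U$, and $\Delta_\omega\psi\geq c$ in $U$
whenever $\omega_N\geq1/2$. By compactness there is $K_1>0$ such that
$MK_1u^2-\psi>0$ on $Z\cap\partial U$. We apply Lemma~\ref{l:two} with
$\Lambda(t)=K_1t^3/3$ on a neighborhood of $u(\overline B)$, and with
\begin{gather*}
\phi:=s\,\psi(x)+Ks^2,\qquad
\K:=\{x\in\overline U,\ s\leq\bar s\},\\
\Op:=\{x\in U,\ 0<s<\bar s,\ \omega_N>1/2\},
\end{gather*}
where $\bar s<r$. We have $\nabla_y\phi=(\psi+2Ks)\omega$ and
$\nabla_x\phi+\nabla_y\phi=s\nabla\psi$, so that \eqref{f:two1} holds. The
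three quantities in \eqref{f:two2} are
$2K-2\partial_\omega\psi+s\psi_{\omega\omega}$, $2K$ and $s\Delta_\omega\psi$.
Thus \eqref{f:two2} holds for large $K$.

With $d:=M-(u(y)-u(x))/s\geq0$ we can write
\[
\Theta_\eps/s=\left(1-\eps K_1u(x)^2\right)d
+\eps\left[MK_1u(x)^2-\psi(x)+O(s)\right].
\]
If $\bar s$ is small, the square bracket is positive for $x\in\partial U$
close to $Z$. For the remaining $x\in\partial U$ we have $d\geq c$, by the
definition of $Z$. We also have $d\geq c$ when $s=\bar s$, since there are no
steep segments, and $d\geq3M/8$ when $\omega_N\leq1/2$. Therefore
$\Theta_\eps\geq0$ on $\K\setminus\Op$ for small $\eps$. On the other hand,
since $x_0\in Z$, there are pairs tending to $(x_0,x_0)$ along which $d\to0$
and $\Theta_\eps/s\to-\eps\psi(x_0)<0$. This contradicts Lemma~\ref{l:two}.

\smallskip
\textsl{Step 2: near the flat point, $\Sigma$ is a smooth minimal hypersurface
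contained in $Z$.}

Suppose that there are points $(x_1',\chi(x_1'))\notin Z$ arbitrarily close to
the flat point. Then $\psi:=e^{-\alpha|x'-x_1'|^2}$ has a local maximum on
$\Gamma$ at some point of $B$ with $x'\neq x_1'$. For horizontal $v$ and
$\omega_N\geq1/2$ we have $|\Pi_\omega v|\geq|v|/2$. Hence Step~1 is violated
for large $\alpha$. So $\Gamma=\Sigma$ locally.

Let $\chi_1\in C^2$ touch $\chi$ from above, and let
$\rho:=x_N-\chi_1(x')$. Step~1, applied to $e^{\alpha\rho}$, gives unit
vectors $\omega_\alpha$ with
$\alpha|\Pi_{\omega_\alpha}\nabla\rho|^2+\Delta_{\omega_\alpha}\rho\leq0$ at
the contact point. Letting $\alpha\to+\infty$ we get $\Delta_\nu\rho\leq0$.
The symmetric inequality holds for functions touching from below. Thus $\chi$
is a viscosity solution of the minimal surface equation.

In a small ball this equation has a smooth solution $\tilde\chi$, continuous
up to the boundary, with the same boundary values as $\chi$
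\cite[Chapter~16]{GT}. On any smaller ball, $\tilde\chi\mp\eps e^{\alpha x_1}$
is a strict supersolution, respectively subsolution, for large $\alpha$ and
small $\eps$. Hence $\chi=\tilde\chi$.

\smallskip
\textsl{Step 3: near the flat point, $\Sigma$ is a piece of a hyperplane.}

Assume that the principal curvatures $\kappa_i$ do not all vanish at
$x_0\in\Sigma$. Now let $d$ be the distance from $\Sigma$, on the side
$\{u>0\}$. Since $\sum\kappa_i=0$, in a ball $B_r(x_0)$ we have
\[
\Delta d=\sum_i\frac{\kappa_i}{1+\kappa_id}
=-d\sum_i\frac{\kappa_i^2}{1+\kappa_id}\leq-cd .
\]
In $U:=B_r(x_0)\cap\{u>0,\ d<d_0\}$ consider
\[
w:=Md-\eps\,(d\psi+Kd^2),\qquad \psi:=r^2/2-|x-x_0|^2 .
\]
We fix $K$ large, then $d_0\leq r^2/(2K)$, and then $\eps$ small. Since
$|\nu-\nabla d|\leq C\eps d$ and $D^2d\,\nabla d=0$, we find
\[
w_{\nu\nu}\leq-\eps(K-C_1)+C\eps^2<0,\qquad
\Delta_\nu w\leq-cd+C\eps d<0,
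\]
with $C_1$ independent of $K$. Moreover $u\leq w$ on $\partial U$. Indeed
$u\leq Md$, the inequality is strict on $\{d=d_0\}$ because there are no steep
segments, and $d\psi+Kd^2\leq0$ on the rest of $\partial U$. By comparison,
$u\leq w$ in $U$. At a regular point $x\in\Sigma$ close to $x_0$, which exists
by Lemma~\ref{l:reg}, this gives $M\leq M-\eps\psi(x)$, a contradiction.

\smallskip
\textsl{Step 4: conclusion.}
Let $P$ be the hyperplane just found, and let $W\neq\emptyset$ be the interior
of $P\cap\Gamma$ relative to $P$. Steps 2 and 3 apply at every flat point of
$\overline W$, and show that such a point belongs to $W$. Hence $W\setminus S$
is open and closed in $P\setminus S$. By \eqref{f:conn}, $P\subset\Gamma$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{t:rigid}]
By Lemmas~\ref{l:steep} and~\ref{l:plane} we may assume that $u=0$ on
$P:=\{x_N=0\}\subset Z$. At the regular points of $P$ we have
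$\nabla u=\pm Me$. The sign is constant near each flat point, hence on all of
$P$ by \eqref{f:conn}, and we may assume that it is positive. Let $\Sol_P$ be
the class of the functions in $\Sol$ with all these properties. By symmetry it
is enough to prove that every $u\in\Sol_P$ equals $Mx_N$ for $x_N>0$. Note
that $u\leq Mx_N$ there.

\smallskip
\textsl{Claim: if $u\in\Sol_P$ is constant on $\{x_N=t\}$, $t>0$, then
$u=Mx_N$ in $\{0<x_N<t\}$.}

Let the constant be $bt$. If $b=M$, the Lipschitz bound gives the claim.
Otherwise choose $m\in\E$ with $b<m<M$, and let
$w:=mx_N-\eta x_N^2+\eps\sqrt{1+|x'|^2}$. For $\eta$ small and $\eps\ll\eta$,
in the slab $|\nabla w|$ stays in a compact subset of $\E$,
$w_{\nu\nu}\leq-\eta$ and $\Delta_\nu w\leq C\eps$. Thus $\mathcal L_nw<0$.
Since $u$ is bounded in the slab, comparison in large cylinders gives
$u\leq w$. Letting $\eps\to0$ we get $u\leq mx_N$, which is impossible near a
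regular point of $P$.

\smallskip
\textsl{Case (a).}
If $u=Mx_N$ on an upward vertical half-line, then $u\geq Mx_N$, as in
Lemma~\ref{l:steep}, and we are done. Assume that there is no such half-line,
and let $0$ be a regular point. Since $Mx_N-u$ is non-decreasing in $x_N$, by
compactness there is $t>0$ such that $u<Mx_N$ on $\{|x'|\leq1,\ x_N=t\}$. Let
\[
\rho:=x_N-t|x'|^2,\qquad U:=\{\rho>0,\ x_N<t\},\qquad
w:=Mx_N-\eps(e^{\alpha\rho}-1).
\]
For $\alpha$ large and then $\eps$ small we have
$w_{\nu\nu}\leq-\frac12\eps\alpha^2e^{\alpha\rho}$ and
$\Delta_\nu w\leq C\eps\alpha e^{\alpha\rho}$ in $U$, and $u\leq w$ on
$\partial U$. As $M\in\E$, it follows that $\mathcal L_nw<0$ and $u\leq w$ in
$U$. Hence $\partial_Nu(0)\leq M-\eps\alpha$, a contradiction.

\smallskip
\textsl{Case (b).}
Assume that $b:=\inf_{x_N>0}u/x_N<M$, and let $(x_k',t_k)$ be a minimizing
sequence. A subsequence of $u_k(x):=u((x_k',0)+t_kx)/t_k$ converges to some
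$v\in\Sol$, with $v=0$ on $P$, $v\geq bx_N$ for $x_N>0$, and $v(e)=b$. By
Remark~\ref{r:usc}, $P\subset Z(v)$. If $x\in P$ is regular for $v$,
Lemma~\ref{l:eps}(ii) gives $|\nabla u_k-\nabla v(x)|\leq M/2$ near $x$ for
large $k$. Hence $\nabla v(x)=Me$, and $v\in\Sol_P$.

Let $b\neq0$, and suppose that $v(x_1',1)>b$ for some $x_1'$. Maximize
$-(x_N-1)^2-\eta|x'-x_1'|^2$ on $\{v=bx_N\}\cap\{|x_N-1|\leq1/2\}$. As
$\eta\to0$ the maximum points satisfy $x_N\to1$, and so $x'\neq x_1'$ for small
$\eta$. This contradicts Lemma~\ref{l:oblique}. Thus $v=b$ on $\{x_N=1\}$, and
the Claim gives $b=M$, a contradiction.

If $b=0$ we use the strong maximum principle, as in \cite{Cel}. The function
$v\geq0$ vanishes somewhere in the open half-space, but not identically. So
there is a ball $B_R(x_1)$ in the half-space which contains a zero of $v$, with
$v(x_1)>0$. Take $r$ such that $v>0$ on $\overline B_r(x_1)$. The function
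\[
w(x):=\int_{|x-x_1|}^R(g')^{-1}(\eps t^{1-N})\,dt
\]
is a positive solution in the annulus $\{r<|x-x_1|<R\}$, and $w\leq v$ on its
boundary for small $\eps$. Testing both equations with $(w-v)_+$ and using
strict convexity, we get $v\geq w>0$ in the annulus, a contradiction.

\smallskip
\textsl{Case (c).}
Assume that the conclusion fails. After a vertical translation and the
addition of a constant, we may suppose that $u=Mx_N$ in no slab $\{0<x_N<t\}$.
We may also suppose that $u$ is odd in $x_N$. Indeed, the odd reflection of
the upper half of $u$ belongs to $\Sol_P$, with momentum
$(-p',p_N)(x',-x_N)$ in the lower half-space.

Then $u$ is constant on no hyperplane $P'\neq P$. For parallel hyperplanes this
follows from the Claim. Otherwise $\haus(P\cap P')>0$, so that $P\cap P'$
contains a regular point, where $\nabla u$ would vanish. By
Lemmas~\ref{l:steep} and~\ref{l:plane}, there are no steep segments and no flat
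points outside $P$. Thus $|Z|=0$, $|\nabla u|<M$ a.e., and
$|p|\leq\bar\gamma:=g'_-(M)$.

We conclude with a flux estimate (compare \cite{LS}). The field
$Y:=\bar\gamma e-p$ is divergence free, satisfies $|Y|^2\leq2\bar\gamma Y_N$,
and has essential limit $0$ at each regular point of $P$. Let
$\varphi\in C_c^\infty(\R^{N-1})$. Testing with
$\varphi(x')^2\min\{(x_N)_+/\eps,1\}(1-x_N)_+$ and letting $\eps\to0$, we get,
with $\mathcal T:=\{0<x_N<1\}$,
\[
\int_{\mathcal T}Y_N\varphi^2
=2\int_{\mathcal T}(1-x_N)\,\varphi\,Y\cdot\nabla\varphi
\leq C\Big(\int_{\mathcal T}Y_N\varphi^2\Big)^{1/2}
\|\nabla\varphi\|_{L^2(\R^{N-1})}.
\]
Since $N-1\leq2$, we can take $\varphi=1$ on any given ball, with
$\|\nabla\varphi\|_{L^2}$ arbitrarily small. Hence $p=\bar\gamma e$ in
$\mathcal T$. By strict convexity $\nabla u=Me$ there, a contradiction.
\end{proof}

\section{Continuity of the gradient and applications}\label{s:proof}

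The rigidity theorem provides the scale at which Lemma~\ref{l:eps}(ii)
applies.

\begin{lemma}\label{l:max}
For all $M,\delta>0$ there is $\tau\in\,]0,1[$ with the following property.
Let $u$ be a solution in $B_{1/\tau}$ with $|\nabla u|\leq M+\tau$ and
$\|f\|_*\leq\tau$. Assume that $0$ is a Lebesgue point of $\nabla u$, and that
$|\nabla u(0)|\geq M-\tau$. Then $|\nabla u-\xi|\leq\delta$ in $B_{1/2}$ for
some $\xi\in\R^N$.
\end{lemma}

\begin{proof}
We may assume that $\delta\leq M/8$. Let $\eps$ be given by
Lemma~\ref{l:eps}(ii) with $L=M+1$ and $m=M$, and set
\[
E(u,r):=\min_{|\xi|=M}r^{-N}\int_{B_r}|\nabla u-\xi| .
\]
It is enough to show that $E(u,1)\leq\eps$ when $\tau$ is small. Assume that
this fails for solutions $u_k$ corresponding to $\tau_k\to0$. The function
$E(u_k,\cdot)$ is continuous, and its limit at $0$ is at most $|B_1|\tau_k$.
So, for large $k$, $E(u_k,r_k)=\eps$ for some $r_k\in\,]0,1[$.

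By Lemma~\ref{l:basic}(ii), a subsequence of $(u_k(r_kx)-u_k(0))/r_k$
converges to some $u\in\Sol$ with $E(u,1)=\eps$. By Remark~\ref{r:usc},
$0\in Z(u)$, and by the choice of $\eps$ this point is flat.
Theorem~\ref{t:rigid} gives $E(u,1)=0$, a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{t:main}]
(i) By Lemma~\ref{l:basic}(i), $u$ is a solution near any given point $x_0$,
with $\|f\|_*<+\infty$. Let
$M:=\lim_{r\to0}\|\nabla u\|_{L^\infty(B_r(x_0))}$. We show that the essential
oscillation of $\nabla u$ on $B_r(x_0)$ tends to zero with $r$. This is clear
if $M=0$.

Let $M>0$ and $\delta>0$, and take $\tau$ from Lemma~\ref{l:max}. For small
$r\leq1$ we have $r\|f\|_*\leq\tau$ and $|\nabla u|\leq M+\tau$ in
$B_{2r/\tau}(x_0)$. There is a Lebesgue point $x_1\in B_{r/4}(x_0)$ with
$|\nabla u(x_1)|\geq M-\tau$. Applying the lemma to $u(x_1+rx)/r$, we see that
the oscillation of $\nabla u$ on $B_{r/4}(x_0)\subset B_{r/2}(x_1)$ is at most
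$2\delta$. Since $x_0$ is arbitrary, $\nabla u$ has a continuous
representative.

(ii) Let $M:=\|\nabla u\|_{L^\infty(\R^N)}>0$. Given $\delta>0$, choose $x_1$
with $|\nabla u(x_1)|\geq M-\tau$. Lemma~\ref{l:max} applies to $u(x_1+rx)/r$
for every $r>0$. Hence the oscillation of $\nabla u$ on $\R^N$ is at most
$2\delta$.
\end{proof}

For smooth Lagrangians the result cannot be improved.

\begin{corollary}\label{c:iff}
Let $N\geq2$, and let $g\in C^1([0,+\infty[)\cap C^2(]0,+\infty[)$ be convex,
with $g'(0)=0$. All the locally Lipschitz local minimizers of
$\int_\Omega g(|\nabla u|)\,dx$ are of class $C^1$ if and only if $g$ is
strictly convex.
\end{corollary}

\begin{proof}
Sufficiency follows from Remark~\ref{r:C2} and case (b). Conversely, let $g$
be affine on $[s_1,s_2]$, with $0<s_1<s_2$, and let $0\in\Omega$. The function
$\max\{s_1x_N,s_2x_N\}$ has a constant momentum, hence it is a local
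minimizer.
\end{proof}

Combining Theorem~\ref{t:main} with known Lipschitz estimates we obtain $C^1$
solutions of Dirichlet problems with no symmetry.

\begin{corollary}
Let $\Omega$ be bounded and convex, and let the Lipschitz boundary datum $u_0$
satisfy the bounded slope condition.
\begin{itemize}
\item[(i)] If $g$ satisfies (g1)--(g2), possibly with linear growth, then
$\int_\Omega g(|\nabla u|)\,dx$ has a minimizer among the Lipschitz functions
equal to $u_0$ on $\partial\Omega$, and this minimizer belongs to
$C^1(\Omega)$.
\item[(ii)] If $g(s)=s^2+k(s)$, with $k$ convex and non-decreasing, and
$f\in L^\infty(\Omega)$, then $\int_\Omega[g(|\nabla u|)+fu]\,dx$ has a
minimizer in $u_0+W^{1,1}_0(\Omega)$, and every minimizer belongs to
$C^1(\Omega)$.
\end{itemize}
\end{corollary}

\begin{proof}
In (i) a Lipschitz minimizer exists by the Hilbert--Haar theorem
\cite[Chapter~1]{Giu}. In (ii) minimizers exist and are Lipschitz by the Main
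Theorem of \cite{BB}. It remains to apply Theorem~\ref{t:main}.
\end{proof}

\begin{example}
Let $(r_j)$ enumerate the positive rationals, and let
$k(s):=\sum_j2^{-j}(s-r_j)_+$. Then $g_1(s):=s^2+k(s)$ satisfies (a), although
the corresponding Lagrangian fails to be differentiable on a dense family of
spheres. Let $g_2(0)=g_2'(0)=0$, and let $g_2''\geq0$ be continuous,
integrable, and zero exactly on a Cantor set of positive measure. Then $g_2$
has linear growth and satisfies (g1) and (b). In dimension three the theorem
also covers $g_2+k$.
\end{example}

\begin{remark}\label{r:open}
Assumption (g2) is used only in the final part of the proof of
Theorem~\ref{t:rigid}, apart from the weaker requirement on $h$ in case (a).
We do not know whether it can be dropped when $N\geq4$; for this it would be
enough to show that $Mx_N$ is the only element of $\Sol_P$. Nor do we know
whether the density of $\E$ can be replaced by strict convexity when $g$ is
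not of class $C^2$.
\end{remark}

\end{document}
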